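# Exact Equilibria in Polyhedral Games with Polynomially Many Best Responses and No Condition Numbers

Claude

*Autonomous unpublished manuscript*

## Abstract

We study exact equilibrium computation in games whose strategy sets are integral polytopes available only through best-response oracles. Known guarantees in this model depend on condition numbers or on the bit length of the payoffs. We remove this dependence. For a zero-sum game of size $n$ with arbitrary real payoffs, we compute an exact Nash equilibrium in either of two ways:

1. with $n^{O(1/\epsilon)}$ oracle calls and $2^{O(n^\epsilon)}$ arithmetic operations, for any fixed $\epsilon>0$;
2. with $n^{O(\log n)}$ oracle calls and operations.

The same bounds hold for exact coarse correlated equilibria and $\Phi$-equilibria of multiplayer polyhedral games, and for linear programs over an oracle polytope with arbitrary real side constraints. All of these follow from a new cutting-plane method. It intersects a real subspace with integer constraints supplied by an oracle, in a number of steps that does not depend on the subspace. Whether the running time can be made strongly polynomial remains open.

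## 1 Introduction

In many games the pure strategies are too numerous to list, yet a best response is easy to find. Matchings, matroid bases and contingent plans in a game tree are examples. Solving such games through best responses is an idea as old as fictitious play (Brown, 1951), and it underlies the double oracle method (McMahan et al., 2003). The basic question is how many best responses an equilibrium costs.

Chakrabarti, Farina and Kroer (2023) gave learning dynamics for polyhedral zero-sum games whose last iterate converges linearly while using only a linear optimization oracle. Their rate depends on the facial distance of the strategy polytopes and on an error-bound constant of the payoff matrix. No function of the dimension bounds the second constant. The ellipsoid method avoids both constants and is exact, but its cost grows with the bit length of the payoffs (Grötschel, Lovász and Schrijver, 1988, hereafter GLS).

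For explicitly given polytopes, the dependence on the numbers has recently been removed. OpenAI (2026) announced a strongly polynomial algorithm for linear programming. That algorithm needs the full list of constraints. It cannot be applied to a polytope known only through an oracle, and even the matching polytope has no polynomial-size extended formulation (Rothvoss, 2017). We ask whether the numbers can be removed in the oracle model as well.

### 1.1 Contributions

We give deterministic algorithms whose oracle calls and arithmetic operations are bounded in terms of the size of the game alone.

**Theorem 1** (Informal; full versions in Theorems 8–10). *Let the strategy sets be $0/1$ polytopes given by best-response oracles, and let the payoffs be arbitrary reals. An exact Nash equilibrium of a zero-sum game, or an exact coarse correlated equilibrium of a multiplayer game, can be computed with polynomially many oracle calls in subexponential time. It can also be computed in quasi-polynomial time. No bound depends on the payoffs.*

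**Theorem 2** (Informal; full version in Theorem 7). *Within the same bounds, a cutting-plane method either finds a point of a real affine subspace that a separation oracle accepts, or collects integer constraints that no point of the subspace satisfies.*

Frank and Tardos (1987) showed that a real *objective* can be optimized over an oracle polytope in strongly polynomial time. Theorem 2 allows real *constraints* too, at a quasi-polynomial cost. We are not aware of an earlier subexponential bound for this problem that is independent of the real data.

| Method | Strategy sets | Dependence on payoffs | Oracle calls | Time |
|---|---|---|---|---|
| Chakrabarti et al. (2023), accuracy $\epsilon'$ | oracle | condition number | $O(\log^2(1/\epsilon'))$ | conditioned |
| Ellipsoid method (GLS) | oracle | bit length $\ell$ | $\mathrm{poly}(n,\ell)$ | $\mathrm{poly}(n,\ell)$ |
| OpenAI (2026) | explicit | none | not applicable | $\mathrm{poly}(n)$ |
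| **This paper** | oracle | **none** | $n^{O(1/\epsilon)}$ | $2^{O(n^\epsilon)}$ |
| **This paper** | oracle | **none** | $n^{O(\log n)}$ | $n^{O(\log n)}$ |

*Table 1: Methods for zero-sum polyhedral games of size $n$. All but the first are exact. The first row hides the dependence on facial distance and on the error-bound constant.*

The idea is to write an unknown solution as $\sum_j\lambda_jv_j$, with small integer vectors $v_j$ and coefficients of very different magnitudes. We then learn the magnitudes together with subspaces that contain the $v_j$. Tracking all $n$ terms at once would take exponential time. Instead, each level of a recursion tracks a small sample of the terms and passes the few that it underestimates to the next level.

Our algorithms are centralized and are not no-regret dynamics. Their exponents are large, and we make no claim about practical performance.

### 1.2 Related Work

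**Best-response methods.** Follow the Perturbed Leader and its optimistic variant (Kalai and Vempala, 2005; Suggala and Netrapalli, 2020) need a number of oracle calls polynomial in the inverse accuracy. Double oracle is exact but can take exponentially many iterations (Zhang and Sandholm, 2024). Exact correlated equilibria and $\Phi$-equilibria are computed in weakly polynomial time by the ellipsoid-against-hope method (Papadimitriou and Roughgarden, 2008; Jiang and Leyton-Brown, 2015; Farina and Pipis, 2024). We use their reduction and replace its ellipsoid method.

**Exact optimization with oracles.** Norton, Plotkin and Tardos (1992) handle a fixed number of real side constraints when the oracle is an algorithm that can be simulated parametrically. Dadush, Végh and Zambelli (2022) find exact solutions in the oracle model, with bounds that depend on a condition number of the constraint matrix.

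**Recursive price search.** Recent algorithms for $\ell_\infty$-contractions and linear programs search over logarithmic scales (Soleymani and Farina, 2026; OpenAI, 2026). We take two ideas from OpenAI's algorithm, as described by Comin (2026) and by Li, Tang and Fang (2026). The first is a recursion of logarithmic depth in which experts bid on a few demands and compare them with prices. The second is to replace logarithms of determinants by short integers, restarting when a new scale appears and bounding the restarts by counting polynomials. No result of these preprints is assumed here.

That search works on a known list of coordinates and receives a sign for each. In our problem the role of the coordinates is played by unknown vectors from an exponential family, and a query returns a single hyperplane. The search of Section 3 is built for this setting. It also draws on weighted majority (Littlestone and Warmuth, 1994), on Clarkson's (1995) reweighting, and on the balancing idea behind Forster's (2002) transform.

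## 2 Notation and Preliminaries

We write $\lg x=\log_2|x|$ and assume $n\ge2$. A vector $a\in\mathbb Z^n$ is *short* if $\|a\|_\infty\le2^n$. Any polynomial bit length can be made short by adding dummy coordinates.

### 2.1 Computational Model and Oracles

Additions, subtractions, multiplications, divisions and comparisons of reals have unit cost. Operations on integer control data are charged at bit cost. A problem is solved *within the standard bounds* if there are deterministic algorithms that use

- (a) $n^{O(1/\epsilon)}$ oracle calls and $2^{O(n^\epsilon)}$ operations, for each fixed $\epsilon\in(0,1]$, and
- (b) $n^{O(\log n)}$ oracle calls and operations,

and if, on rational input, every number they compute has bit length polynomial in the input length.

An *oracle polytope of size $n$* lies in a space of dimension at most $n$ and has integer vertices with entries at most $2^n$ in absolute value. It is accessed through an oracle that returns a vertex maximizing a given linear function. As in Chakrabarti et al. (2023), we call this a best-response oracle.

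Let $L\subseteq\mathbb R^n$ be a subspace given by a real basis. A *cut oracle* is queried at points $x\in L$ with $x_1=1$. It either accepts $x$ or returns a short $a$ with $\langle a,x\rangle<0$. Its answers may be adversarial.

### 2.2 Game-Theoretic Notions

A *zero-sum polyhedral game* is the problem $\min_{x\in\mathcal X}\max_{y\in\mathcal Y}\langle Ax,y\rangle$, where $\mathcal X,\mathcal Y$ are oracle polytopes of size $n$ and $A$ is a real matrix.

A *multiplayer polyhedral game* of size $n$ has at most $n$ players, with oracle polytopes $\mathcal X_i$ of size $n$. Each utility $u_i$ is a real combination of at most $n$ monomials, and each monomial contains at most one coordinate of each player. This covers polymatrix games and extensive-form games in sequence form.

Let $\Phi_i$ be an oracle polytope of affine maps $\mathcal X_i\to\mathcal X_i$. A distribution over vertex profiles $v$ is a *$\Phi$-equilibrium* if
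$$\mathbb E\,[u_i(\psi(v_i),v_{-i})-u_i(v)]\le0\qquad\text{for all } i \text{ and all }\psi\in\Phi_i .$$
Constant maps give coarse correlated equilibria, and the oracle for $\Phi_i$ is then the oracle for $\mathcal X_i$. When each $\mathcal X_i$ is a simplex, stochastic matrices give correlated equilibria.

### 2.3 Filtrations and Cuts

A *filtration* $F$ is a chain of subspaces $\mathbb R^n=F_0\supseteq F_1\supseteq\cdots$ that eventually reaches $\{0\}$. Its *height* is the last index with $F_\ell\ne\{0\}$. We store only its distinct members and the indices where they change. For a nonzero subspace $G$ and a nonzero vector $a$, define
$$\operatorname{price}_F(G)=\max\{\ell:G\subseteq F_\ell\},\qquad \operatorname{lev}_F(a)=\max\{\ell:F_\ell\not\subseteq a^\perp\}.$$
A nonzero vector is identified with its span when we speak of its price. If $G\not\subseteq a^\perp$, then $\operatorname{price}_F(G)\le\operatorname{lev}_F(a)$. We say that $a$ *hits* $G$ in $F$ if $G\not\subseteq a^\perp$ and equality holds.

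A *target* is a list of at most $n$ *slots* $(v_j,u_j)$. Here $v_j$ is a nonzero vector and $u_j\in\{0,\dots,R\}$ is its *demand*. The *surplus* of slot $j$ in $F$ is
$$s_F(j)=u_j-\operatorname{price}_F(v_j).$$

**Definition.** A vector $a$ is a *$p$-cut* for $F$ if it hits no $v_j$ for which at most $p$ slots have surplus strictly larger than $s_F(j)$.

A $0$-cut spares the slots of maximum surplus, while an $(n-1)$-cut spares every slot.

## 3 Searching over Filtrations

Suppose that a routine $\textsf{Base}$ returns a nonzero short vector for each filtration. This section turns $0$-cuts into an $(n-1)$-cut without knowing the target. Proofs are in Appendix A.

Let $R\le2^{\mathrm{poly}(n)}$, fix a depth $1\le D\le\lg n$, and set
$$\gamma=\lceil n^{1/D}\rceil,\qquad k=\lceil C\gamma\ln n\rceil,\qquad \eta=\frac1{4n^2},$$
$$\Lambda=k\big(n+\lceil\lg(DR+1)\rceil\big),\qquad M=2n(\Lambda+1)+1,$$
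where $C$ is a sufficiently large constant.

An *expert* is a vector of integer bids $b=(b_1,\dots,b_k)$, together with subspaces $G_{b,1},\dots,G_{b,k}$ and a weight. Its *gap* in a filtration $H$ is $\max_i\,(b_i-\operatorname{price}_H(G_{b,i}))$. A vector *strikes* the expert if the gap is nonnegative and the vector hits $G_{b,i}$ for some maximizing index $i$. Experts of weight zero are ignored.

**Lemma 3** (Balanced proposals). *Suppose the bids lie in $\{0,\dots,B\}$ and $F$ has height at most $B$. There is a filtration $H$ of height at most $B$, with $H_\ell\supseteq F_\ell$ for all $\ell$, such that:*

1. *the experts with positive gap hold at most an $\eta n$ fraction of the weight;*
2. *every $a$ with $\operatorname{lev}_H(a)>\operatorname{lev}_F(a)$ strikes at least an $\eta$ fraction of the weight.*

> **Algorithm 1: $\textsf{Cut}(d,F)$**
>
> If $d=0$, return $\textsf{Base}(F)$.
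>
> Let $B=(D-d+1)R$. For every $b\in\{0,\dots,B\}^k$, create an expert of weight $1$ with all $G_{b,i}=\mathbb R^n$.
>
> Repeat the following *probe* until $M$ answers have been recorded.
>
> 1. Take $H$ from Lemma 3, or $H=F$ if all weights are zero. Let $a=\textsf{Cut}(d-1,H)$.
> 2. If $\operatorname{lev}_H(a)>\operatorname{lev}_F(a)$, update each struck expert. For the first maximizing index $i$ that is hit, replace $G_{b,i}$ by $G_{b,i}\cap a^\perp$ and halve the weight. If this subspace becomes $\{0\}$, set the weight to zero.
> 3. Otherwise, record $a$ as an *answer* and double the weight of every expert with positive gap.
>
> Open $\lfloor\Lambda+M/(2n)\rfloor+1$ empty groups. Process the answers in order. An answer of level $\ell$ in $F$ joins the first group whose members of level $\ell$ do not span it, as linear functions on $F_\ell$. Return an answer that joins no group.

Let $F^0$ be the filtration of height zero.

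**Theorem 4.** *$\textsf{Cut}(D,F^0)$ makes $n^{O(D)}$ calls to $\textsf{Base}$ and uses $2^{O(n^{1/D}\log^2n)}$ other operations. It returns a vector $a$ produced by $\textsf{Base}$. For every target for which all outputs of $\textsf{Base}$ were $0$-cuts, $\langle a,v_j\rangle=0$ for all $j$. Each queried filtration has height at most $DR$, and its members are spanned by integer vectors with $O(n^2)$-bit entries.*

## 4 A Cutting-Plane Method without Condition Numbers

We now implement $\textsf{Base}$ with a cut oracle. The natural demands are the numbers $\lg\lambda_j$, but their range depends on $L$. We therefore replace the logarithms of all relevant determinants by integers of polynomial bit length. Proofs are in Appendices B and C.

**Lemma 5** (Calibration). *Let $\sigma,m_0\le\mathrm{poly}(n)$ be positive integers. Suppose nonzero reals $\Delta$ arrive online. Each is the value, at one fixed point of $\mathbb R^{n^2}$, of an integer polynomial of degree at most $n$ with $\mathrm{poly}(n)$-bit coefficients.*

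*With $\mathrm{poly}(n)$ operations per arrival, we can either assign an integer $\widehat{\lg}\,\Delta$ of absolute value at most $2^{\mathrm{poly}(n)}$, or declare a restart. There are $O(n^2\log n)$ restarts in total.*

*Between restarts the following holds. Let $X=\sum\pm\lg\Delta$ have at most $\sigma$ terms, and let $\widehat X=\sum\pm\widehat{\lg}\,\Delta$ be the corresponding sum. Then*
$$|X-\widehat X|\le\sigma,\qquad\text{or}\qquad X,\widehat X\ge m_0,\qquad\text{or}\qquad X,\widehat X\le-m_0. \tag{1}$$
*On rational input, all numbers computed have polynomial bit length.*

Assume that $x_1$ is not identically zero on $L$. We extend the cut oracle to all of $L$. At a point with $x_1\le0$ it returns $e_1$ without a query, and otherwise it queries $x/x_1$. Every returned vector $a$ then satisfies $\langle a,x\rangle\le0$ and is not identically zero on $L$.

**Lemma 6** (Base routine). *For a suitable $R\le2^{\mathrm{poly}(n)}$, there is an implementation of $\textsf{Base}$ that uses $\mathrm{poly}(n)$ operations and oracle calls and outputs a vector returned by the extended oracle. It has the following property.*

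*Suppose a run of $\textsf{Cut}(D,F^0)$ ends with no acceptance and no restart. Let $x\in L\setminus\{0\}$ satisfy $\langle a,x\rangle\ge0$ for every vector $a$ returned during the run. Then there is a target with $x\in\operatorname{span}\{v_j\}$ for which all outputs of $\textsf{Base}$ were $0$-cuts.*

Together with Theorem 4, the lemma shows that a completed run finds an equation satisfied by all solutions. Repeating this at most $n$ times gives our main result.

**Theorem 7.** *Let $L\subseteq\mathbb R^n$ be any real subspace with a cut oracle, and let $1\le D\le\lg n$. A deterministic algorithm uses $n^{O(D)}$ oracle calls and $2^{O(n^{1/D}\log^2n)}$ operations, and does one of the following:*

- *it finds an accepted point;*
- *it stops with returned vectors $a^1,\dots,a^T$ such that no $x\in L$ has $x_1>0$ and $\langle a^t,x\rangle\ge0$ for all $t$.*

*On rational input, all numbers computed have polynomial bit length.*

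Taking $D=\Theta(1/\epsilon)$ or $D=\lfloor\lg n\rfloor$ gives the standard bounds.

### 4.1 Exact Equilibria

The following results are proved in Appendix D.

**Theorem 8.** *An exact Nash equilibrium of a zero-sum polyhedral game can be computed within the standard bounds. Each strategy is returned as a mixture of at most $n+1$ vertices.*

**Theorem 9.** *Let $\mathcal X$ be an oracle polytope of size $n$, and let $c,Q,d$ be real data, where $Q$ has at most $n$ rows. The program $\max\{\langle c,x\rangle:x\in\mathcal X,\ Qx\le d\}$ can be solved exactly, or found infeasible, within the standard bounds.*

**Theorem 10.** *An exact $\Phi$-equilibrium of a multiplayer polyhedral game, with polynomial support, can be computed within the standard bounds. In particular, this holds for coarse correlated equilibria.*

## 5 Conclusions

Exact equilibria of polyhedral games can be computed from best responses at a cost that depends on neither condition numbers nor the size of the payoffs. Polynomially many best responses suffice in subexponential time, and quasi-polynomial time suffices overall.

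We have not obtained a strongly polynomial algorithm. Each level of Algorithm 1 makes polynomially many recursive calls, because one hyperplane may carry little information. The explicit algorithm of OpenAI (2026) needs only a constant number below its root. Closing this gap in the oracle model is the main question we leave open.

## Appendix A: Search Proofs

### Proof of Lemma 3

Assign an integer $q(G)\in\{0,\dots,B\}$ to each distinct subspace held by an expert. For $\ell\ge1$, put
$$H(q)_\ell=F_\ell+\sum_{G:\,q(G)\ge\ell}G .$$
Let $\bar w$ be the normalized weights, and let $q$ minimize
$$\Psi(q)=\eta\sum_{\ell\ge1}\dim H(q)_\ell+\sum_b\bar w(b)\max\Big\{0,\ \max_i\big(b_i-q(G_{b,i})\big)\Big\}. \tag{2}$$
Set $H=H(q)$. Replacing each $q(G)$ by $\operatorname{price}_H(G)\ge q(G)$ leaves $H$ unchanged and does not increase $\Psi$. So we may assume that $q(G)=\operatorname{price}_H(G)$.

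For item 1, replace $q$ by $\min\{q+1,B\}$. The new $\ell$-th subspace lies in $H_{\ell-1}$, so the first term of (2) grows by at most $\eta n$. The second term drops by exactly the normalized weight of the experts with positive gap. Minimality gives the claim.

For item 2, let $\ell=\operatorname{lev}_H(a)>\operatorname{lev}_F(a)$, and lower $q(G)$ by one for every $G$ that $a$ hits. The new $\ell$-th subspace lies in $a^\perp$, whereas $H_\ell$ does not. So the first term drops by at least $\eta$. The second term grows by exactly the normalized weight of the struck experts. Minimality again gives the claim. ∎

### Proof of Theorem 4

By induction from the root, the input of $\textsf{Cut}(d,\cdot)$ has height at most $(D-d)R$.

**Termination.** Consider one call with $d\ge1$. The total weight starts at $W_0=(B+1)^k$, and $\lg W_0+kn\le\Lambda$. Step 2 multiplies the total by at most $1-\eta/2$, and Step 3 by at most $1+\eta n$.

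Each halving lowers the dimension of one of the expert's subspaces. Hence every nonzero weight is at least $2^{-kn}$. If all weights are zero, every probe gives an answer. It follows that Step 2 occurs at most $1+(2/\eta)(\Lambda+\eta nM)$ times.

The call therefore makes at most $T=O(n^2\Lambda)\le k\,n^{O(1)}$ probes. For $C$ large enough,
$$T<e^{k/\gamma}. \tag{3}$$

A group holds at most $\dim F_\ell-\dim F_{\ell+1}$ answers of level $\ell$, and so at most $n$ answers in all. The groups together hold at most $n\Lambda+M/2+n<M$ answers. Thus some answer joins no group.

**Correctness.** Fix a completed run and a target for which all outputs of $\textsf{Base}$ were $0$-cuts. We show by induction on $d$ that $\textsf{Cut}(d,F)$ returns a $(\gamma^d-1)$-cut for $F$. The case $d=0$ is the hypothesis.

Let $d\ge1$, $p=\gamma^d-1$ and $p'=\gamma^{d-1}-1$. Among the slots that have at most $p$ slots of strictly larger surplus in $F$, let $t$ be the smallest surplus. Put $S=\{j:s_F(j)>t\}$, so that $|S|\le p$. We must show that the output hits no $v_j$ with $s_F(j)\ge t$.

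Call a probe *light* if at most $p'$ slots have $s_H(j)>t$, and *heavy* otherwise. By induction, the vector $a$ of each probe is a $p'$-cut for its proposal $H$.

*Answers of light probes are $p$-cuts for $F$.* Suppose such an answer $a$ hits $v_j$ in $F$, where $s_F(j)\ge t$. Then
$$\operatorname{price}_F(v_j)=\operatorname{lev}_F(a)=\operatorname{lev}_H(a)\ge\operatorname{price}_H(v_j)\ge\operatorname{price}_F(v_j).$$
So $a$ also hits $v_j$ in $H$, and $s_H(j)\ge t$. Since the probe is light, this contradicts $a$ being a $p'$-cut.

*Few answers come from heavy probes.* Assume there is at least one heavy probe. For each heavy probe, choose $\gamma^{d-1}$ slots of largest surplus in $H$, and call them its *top set*. These slots have $s_H(j)>t$. Since $H$ contains $F$, they lie in $S$, and they form at least a $1/\gamma$ fraction of it.

A uniformly random $k$-tuple from $S$ misses a given top set with probability at most $e^{-k/\gamma}$. By (3), some tuple $(j_1,\dots,j_k)$ meets every top set. Consider the expert with bids $b_i=u_{j_i}-t$. These lie in $\{0,\dots,B\}$, because $t\ge-(D-d)R$ and $u_{j_i}-t>\operatorname{price}_F(v_{j_i})\ge0$.

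We claim that $v_{j_i}\in G_{b,i}$ for all $i$ throughout the call. While this holds,
$$b_i-\operatorname{price}_H(G_{b,i})\ \ge\ s_H(j_i)-t\qquad\text{for every } i. \tag{4}$$
Suppose $a$ strikes the expert at index $i$, and suppose for contradiction that $\langle a,v_{j_i}\rangle\ne0$. Then
$$\operatorname{price}_H(G_{b,i})\le\operatorname{price}_H(v_{j_i})\le\operatorname{lev}_H(a)=\operatorname{price}_H(G_{b,i}).$$
So $a$ hits $v_{j_i}$, and (4) is an equality at $i$. Since $i$ is maximizing and the gap is nonnegative, $s_H(j_i)\ge t$ and $s_H(j_i)\ge s_H(j_{i'})$ for all $i'$.

If the probe is light, the first inequality shows that at most $p'$ slots have larger surplus than $j_i$. If it is heavy, the second inequality shows the same, because the tuple meets the top set. Either way $a$ is not a $p'$-cut, a contradiction. This proves the claim.

The expert therefore keeps a positive weight. By (4), its gap is positive in every heavy probe. If $h$ answers come from heavy probes, comparing its weight with the total gives
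$$2^{h-kn}\le W_0\,e^{\eta nM}.$$
Hence $h\le\Lambda+M/(2n)$.

*The output is a $p$-cut.* There are more than $h$ groups, so one group contains only answers of light probes. Let the output $a$ have level $\ell$ in $F$. On $F_\ell$ it is a linear combination of that group's members of level $\ell$. Each of these members annihilates every $v_j$ of price $\ell$ with $s_F(j)\ge t$. Hence so does $a$. Vectors of any other price are not hit by $a$. This completes the induction.

Since $\gamma^D-1\ge n-1$, the final output hits no $v_j$ in $F^0$. All prices and levels in $F^0$ are zero, so $\langle a,v_j\rangle=0$ for all $j$.

**Implementation.** Each $G_{b,i}$ is an intersection of hyperplanes with short normals. By Cramer's rule it is spanned by integer vectors with $O(n^2)$-bit entries. Every member of a proposal is a sum of such subspaces, so the same holds for it.

At most $n$ different prices occur in a proposal. By induction over the probes, an expert's subspaces and weight are determined by the signs of
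$$b_i-\ell\qquad\text{and}\qquad b_i-b_{i'}-(\ell-\ell'),$$
where $\ell,\ell'$ range over the prices of each past proposal. These expressions define $O(k^2n^2T)$ hyperplanes in $\mathbb R^k$, so there are $n^{O(k)}$ sign patterns. We store one *cell* of experts for each realized pattern. A cell is a system of integer difference constraints, so it can be split and tested for emptiness by shortest paths.

To evaluate (2), split each cell according to which term attains the maximum. We must then sum an affine function over the integer points of a difference system. Eliminate one variable at a time. Split into $O(k^2)$ cases according to its tightest lower and upper bounds, breaking ties by index, and apply the formulas for sums of powers. Each case is again a difference system, with a polynomial summand whose degree has grown by one. This takes $k^{O(k)}\mathrm{poly}(n)$ operations per cell.

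The function $\Psi$ is $L^\natural$-convex. Indeed, its first term is a multiple of the Lovász extension of the submodular function $\mathcal G\mapsto\dim\sum_{G\in\mathcal G}G$, with the members of $F$ included as coordinates fixed at their prices. Its second term is a nonnegative combination of the $L^\natural$-convex functions $\max\{0,\max_i(b_i-q_i)\}$.

An $L^\natural$-convex function on $\{0,\dots,B\}^m$ can be minimized deterministically with $\mathrm{poly}(m,\log B)$ evaluations and operations (Murota, 2003, Section 10.3). Here $m=n^{O(k)}$. There are at most $T^D=n^{O(D)}$ calls to $\textsf{Base}$, and the total work is $n^{O(D+k)}=2^{O(n^{1/D}\log^2n)}$. ∎

## Appendix B: Calibration Proof

### Proof of Lemma 5

We maintain a list of *seeds* $\Delta_1,\dots,\Delta_m$, initially empty, and write $\omega=(\lg\Delta_1,\dots,\lg\Delta_m)$. A restart appends the current arrival to the list. We will ensure that this happens only when its logarithm is at distance more than $1$ from every $\langle\zeta,\omega\rangle$ with $\zeta\in\{0,\pm1\}^m$.

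**There are few seeds.** By this rule, the $2^m$ products of subsets of the seeds have absolute values that differ pairwise by factors greater than $2$. Hence no nontrivial combination of these products with coefficients in $\{0,\pm1\}$ is zero.

Each product is the value of an integer polynomial with at most $(nm+1)^{n^2}$ possible monomials and $m\,\mathrm{poly}(n)$-bit coefficients. There are $2^{2^m}$ subfamilies of products, and their sums must be distinct polynomials. Counting polynomials gives
$$2^m\le(nm+1)^{n^2}\,m\,\mathrm{poly}(n).$$
So $m$ never exceeds a fixed bound $\bar m=O(n^2\log n)$.

**Separating the scales.** Put
$$J=4\sigma(\bar m+1),\qquad Q=2^{\bar m^2}(2J)^{\bar m},\qquad \Theta=Jm_0(2Q)^{\bar m+1}.$$
Given $\alpha\in[-1,1]^m$, we can find integers $1\le q\le Q$ and $p\in\mathbb Z^m$ with $\|q\alpha-p\|_\infty\le1/J$. To do so, approximate $\alpha$ within $1/(2JQ)$ by binary search, and apply the simultaneous approximation algorithm of Lenstra, Lenstra and Lovász (1982) with error $1/(2J)$.

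Following Frank and Tardos (1987), set $\omega^1=\omega$. While $\|\omega^i\|_\infty>\Theta$, find $q_i,p^i$ for $\alpha=\omega^i/\|\omega^i\|_\infty$, and put
$$\rho_i=\|\omega^i\|_\infty/q_i,\qquad\omega^{i+1}=\omega^i-\rho_ip^i .$$
Zero coordinates stay zero, and a largest coordinate becomes zero. So the process stops after $c\le m$ stages, and
$$\|\omega^i\|_\infty\le Q\rho_i,\qquad\|\omega^{i+1}\|_\infty\le\rho_i/J,\qquad\rho_i\ge Jm_0,\qquad\|\omega^{c+1}\|_\infty\le\Theta .$$

**Assigning an integer.** For an arrival $\Delta$, let $\kappa^1=\lg\Delta$. For $i=1,\dots,c$, do the following.

1. Check that $|\kappa^i|\le(m+1)Q\rho_i$.
2. Let $z_i$ be an integer nearest to $\kappa^i/\rho_i$, and put $\kappa^{i+1}=\kappa^i-z_i\rho_i$.
3. Check that $|\kappa^{i+1}|\le(m+1)\rho_i/J$.

Finally, check that $|\kappa^{c+1}|\le(m+1)\Theta$, and let $z_{c+1}=\lfloor\kappa^{c+1}\rfloor$. If any check fails, restart. Otherwise all $|z_i|$ are at most $Z=(\bar m+1)\Theta+1$, and we set
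$$\widehat{\lg}\,\Delta=\sum_{i=1}^{c+1}z_i\,\Xi^{\,c+1-i},\qquad \Xi=4\sigma Z+2m_0 .$$

Suppose $\lg\Delta=\langle\zeta,\omega\rangle+e$ with $\zeta\in\{0,\pm1\}^m$ and $|e|\le1$. Induction gives $z_i=\langle\zeta,p^i\rangle$ and $\kappa^{i+1}=\langle\zeta,\omega^{i+1}\rangle+e$, and all checks pass. So restarts obey the rule stated above.

**Property (1).** Take a signed sum of at most $\sigma$ terms, and let $Z_i$ be the corresponding signed sum of the digits $z_i$. If $Z_1=\dots=Z_c=0$, only the rounding of the last digit matters, and $|X-\widehat X|\le\sigma$.

Otherwise, let $i\le c$ be the first index with $Z_i\ne0$. Then
$$|X-Z_i\rho_i|\le\rho_i/4,\qquad|\widehat X-Z_i\Xi^{\,c+1-i}|\le\tfrac12\Xi^{\,c+1-i}.$$
Both $X$ and $\widehat X$ have the sign of $Z_i$ and absolute value at least $m_0$.

**Cost.** No logarithm is actually computed. After clearing denominators, each test asks for the sign of an integer combination of $1$, $\lg\Delta$ and the $\lg\Delta_j$, with coefficients at most $\Theta^{O(1)}$. Repeated squaring decides it by comparing two products, in $\mathrm{poly}(n)$ operations.

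It remains to bound the bit lengths on rational input. While there are no seeds, we find $\lfloor\lg\Delta\rfloor$ or detect $|\lg\Delta|>\Theta$ by doubling the exponent. The numbers involved have length linear in that of $\Delta$. Once there is a seed, some arrival had $|\lg\Delta|>\Theta$. Then $\Theta$ is at most polynomial in the input length, and so is the length of every power formed. ∎

## Appendix C: Cutting-Plane Proofs

### Proof of Lemma 6

Set $\sigma=2n^2$ and $K=\sigma+n$. We choose an integer $\Gamma=\mathrm{poly}(n)$ in Step 4, and use Lemma 5 with $m_0=n^2\Gamma+n$.

**Step 1: coordinates.** Given $F$, choose an integer basis $f_1,\dots,f_n$ and integers $p_i$ such that $F_\ell=\operatorname{span}\{f_i:p_i\ge\ell\}$. Let $b_1,\dots,b_n$ be integer multiples of the dual basis, and let $B_F$ have rows $b_i$. For $a=\sum_i\alpha_ib_i$,
$$\operatorname{price}_F(v)=\min\{p_i:\langle b_i,v\rangle\ne0\},\qquad\operatorname{lev}_F(a)=\max\{p_i:\alpha_i\ne0\}.$$
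Let $i(a)$ be an index attaining this maximum.

By Theorem 4 and Cramer's rule, there is a fixed $\varphi=\mathrm{poly}(n)$ such that $2^\varphi$ bounds the entries of $B_F$, the $|\alpha_i|$ for short $a$, and $|\langle b_i,v\rangle|$ for $\|v\|_\infty\le2^{2n^2}$.

Let $W$ be an $n\times r$ basis matrix of $L$. Choose rows $i_1,\dots,i_r$ in turn, as follows. Let $\Delta_{h,i}$ be the minor of $B_FW$ on rows $i_1,\dots,i_{h-1},i$ and the first $h$ columns. Calibrate the nonzero ones by Lemma 5, and let $i_h$ maximize $\widehat{\lg}\,\Delta_{h,i}-p_i$ among them.

Define $E_{ih}=\Delta_{h,i}/\Delta_{h,i_h}$. By cofactor expansion, the columns of $E$ lie in $B_FL$. The rows $i_1,\dots,i_r$ of $E$ form a unit lower triangular matrix, so the columns are a basis of $B_FL$.

**Step 2: real scales.** Define *links* $e=(i\to i')$, each with a coefficient $c_e>0$ and an integer $\hat c_e$.

- If $E_{ih}\ne0$, there is a link $(i_h\to i)$ with $c_e=|E_{ih}|$ and $\hat c_e=\widehat{\lg}\,\Delta_{h,i}-\widehat{\lg}\,\Delta_{h,i_h}$.
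- If $p_i\le p_{i'}$, there is a link $(i\to i')$ with $c_e=1$ and $\hat c_e=0$.

For a link $e=(i\to i')$ and $\beta\in\mathbb R^n_{>0}$, put
$$r_e(\beta)=c_e\beta_i/\beta_{i'},\qquad\hat r_e=\hat c_e+p_i-p_{i'} .$$
The choice of pivots gives $\hat r_e\le0$. Call $e$ *tight* if $\hat r_e\ge-\Gamma$. Call $\beta$ *faithful* if
$$|\lg r_e(\beta)-\hat r_e|\le\sigma\ \text{ for tight }e,\qquad\lg r_e(\beta)\le\sigma-\Gamma\ \text{ for all other }e .$$

These conditions are difference constraints of the form
$$\lg\beta_i-\lg\beta_{i'}\le X+O+\sigma,\qquad\text{where}\qquad p_i-p_{i'}\le\widehat X+O. \tag{5}$$
Here $X$ is a signed sum of at most two logarithms of minors, and $O$ is an integer with $|O|\le\Gamma$.

Sum (5) around a simple cycle. The totals satisfy $\widehat X+O\ge0$ and $|O|\le n\Gamma$, so (1) gives $X+O+\sigma\ge0$. Thus there is no negative cycle. The Bellman–Ford algorithm, run with products in place of sums, finds a faithful $\beta$.

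**Step 3: oracle calls.** For $a=\sum_i\alpha_ib_i$, define $g(a,\beta)\in\mathbb R^r$ by
$$g(a,\beta)_h=\sum_i\alpha_iE_{ih}\,\beta_{i_h}/\beta_{i(a)} .$$
Each nonzero summand is $\pm\alpha_i$ times the ratios of the two links $(i_h\to i)$ and $(i\to i(a))$. So its absolute value is at most $2^{\varphi+2\sigma}$. If $x\in L$ and $B_Fx=E\theta$, then
$$\langle a,x\rangle=\beta_{i(a)}\sum_hg(a,\beta)_h\,\theta_h/\beta_{i_h}. \tag{6}$$

Put $\delta=2^{-\Gamma-3}$ and run the central-cut ellipsoid method (GLS, Theorem 3.2.1) in $[-1,1]^r$. At a center $y$ in the cube, query the point of $L$ with $\theta_h=\beta_{i_h}y_h$. By (6), the returned vector $a_t$ has $\langle g(a_t,\beta),y\rangle\le0$. Round $g(a_t,\beta)$ to a dyadic vector $\tilde g_t$ within $\ell_1$-distance $\delta$. Stop if $\tilde g_t=0$, and otherwise cut with the inequality $\langle\tilde g_t,\cdot\rangle\ge\delta$.

After polynomially many steps, the points of the cube that satisfy all cuts have volume less than $(\delta\,2^{-\varphi-2\sigma-2}/n^2)^r$. Then no point $y$ of the cube has $\langle\tilde g_t,y\rangle>4\delta$ for all $t$. Indeed, a cube of that volume centered at $y/2$ would satisfy all cuts.

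By the minimax theorem, some convex combination of the $\tilde g_t$ has $\ell_1$-norm at most $4\delta$. A rational linear program finds one, with coefficients $\mu_t$. By Carathéodory's theorem we may take at most $n+1$ of them to be nonzero. Thus
$$\Big\|\sum_t\mu_t\,g(a_t,\beta)\Big\|_1\le2^{-\Gamma}. \tag{7}$$
The routine outputs a vector $a=a_t$ with $\mu_t\ge1/(n+1)$.

**Step 4: the cut is deep at every faithful scale.** We claim the following for $\Gamma$ large enough.

> **Claim.** Let $\beta'$ be faithful. Let $x\in L$ satisfy $\langle a_t,x\rangle\ge0$ for all $t$ and $|\langle b_i,x\rangle|\le n2^\varphi\beta'_i$ for all $i$. Then the output $a$ satisfies $\langle a,x\rangle<2^{-K}\beta'_{i(a)}$.

Below, $P$ denotes a sufficiently large quantity of order $\varphi+n\sigma$. It does not depend on $\Gamma$.

Write $B_Fx=E\theta$. Every link has $r_e(\beta')\le2^\sigma$. Forward substitution in the rows $i_1,\dots,i_r$ therefore gives
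$$|\theta_h|/\beta'_{i_h}\le n2^\varphi(1+2^\sigma)^{h-1}.$$

Choose a root in each connected component of the undirected graph of tight links. Let $d_i$ be $\beta'_i/\beta_i$ divided by the same ratio at the root of the component of $i$. Along a tight link this ratio changes by a factor of at most $2^{2\sigma}$. Hence $2^{-2n\sigma}\le d_i\le2^{2n\sigma}$, and $r_e(\beta')=r_e(\beta)\,d_i/d_{i'}$ for every tight link $e=(i\to i')$.

Compare the summands of $g(a_t,\beta')_h$ and $g(a_t,\beta)_h$. If both links of a summand are tight, the two versions differ by exactly the factor $d_{i_h}/d_{i(a_t)}$. Otherwise both versions have absolute value at most $2^{\varphi+2\sigma-\Gamma}$.

Put $\vartheta_h=d_{i_h}\theta_h/\beta'_{i_h}$, so that $\|\vartheta\|_\infty\le2^P$. Applying (6) with $\beta'$ gives
$$\left|\,d_{i(a_t)}\frac{\langle a_t,x\rangle}{\beta'_{i(a_t)}}-\langle g(a_t,\beta),\vartheta\rangle\right|\le2^{P-\Gamma}.$$
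Average with the weights $\mu_t$ and use (7). Since every $\langle a_t,x\rangle$ is nonnegative,
$$\langle a,x\rangle\le(n+1)\,2^{2n\sigma+P+1-\Gamma}\,\beta'_{i(a)}.$$
A polynomial choice of $\Gamma$ proves the claim.

**Step 5: the target vectors.** Let $x$ be as in the lemma, and consider the cone
$$\{y:\ \langle a,y\rangle\ge0\text{ for every short }a\text{ with }\langle a,x\rangle\ge0\}.$$
It lies in an orthant, so it is pointed. By Cramer's rule, its extreme rays have integer generators with entries at most $2^{2n^2}$ in absolute value. Carathéodory's theorem writes $x=\sum_j\lambda_jv_j$ with at most $n$ such generators and all $\lambda_j>0$.

Every returned vector $a$ satisfies $\langle a,v_j\rangle\ge0$ for all $j$. By integrality,
$$\langle a,v_j\rangle\ne0\quad\Longrightarrow\quad\lambda_j\le\langle a,x\rangle. \tag{8}$$

**Step 6: the demands.** Consider one call to $\textsf{Base}$, with output $a$, and an index $j$ with $\langle a,v_j\rangle\ne0$. By the Claim and (8), no faithful $\beta'$ satisfies
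$$\beta'_{i(a)}\le2^K\lambda_j\qquad\text{and}\qquad\beta'_i\ge\lambda_{j'}\ \text{ whenever }\langle b_i,v_{j'}\rangle\ne0 .$$
This is an infeasible system of difference constraints, with one extra node for the constant terms. So it has a negative simple cycle. The faithful constraints alone are feasible, so the cycle passes through the extra node.

The cycle therefore consists of the constraint on $\beta'_{i(a)}$, a path of constraints (5) from $i(a)$ to some index $i$, and a constraint $\beta'_i\ge\lambda_{j'}$. This gives $i,j'$ with $\langle b_i,v_{j'}\rangle\ne0$ and
$$\lg\lambda_{j'}-\lg\lambda_j>K+X+O,\qquad p_i-p_{i(a)}\le\widehat X+O, \tag{9}$$
where $X$ has at most $2n$ terms and $|O|\le n\Gamma$. For this call and this $j$, impose the requirement
$$u_{j'}-u_j\ge1+\widehat X+O. \tag{10}$$

We check that all the requirements (10) can be met together. A simple cycle of them has length at most $n$. Summing the first inequality of (9) along it gives totals with $X+O<-K$, where $X$ has at most $2n^2=\sigma$ terms and $|O|\le n^2\Gamma$. The second case of (1) is then impossible, and each of the other two gives $\widehat X+O\le-n$.

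So the right-hand sides of (10) have nonpositive sum around every cycle. Longest paths give an integer solution $u_j\in\{0,\dots,R\}$. The bound $R\le2^{\mathrm{poly}(n)}$ can be fixed in advance from the bound on $|\widehat{\lg}|$.

Finally, suppose the output $a$ of some call hits $v_j$. Then $\operatorname{price}_F(v_j)=p_{i(a)}$, while $\operatorname{price}_F(v_{j'})\le p_i$. By (9) and (10),
$$s_F(j')\ \ge\ u_{j'}-p_i\ \ge\ u_j+1-p_{i(a)}\ >\ s_F(j).$$
So $j$ does not have maximum surplus, and $a$ is a $0$-cut. ∎

### Proof of Theorem 7

While $x_1$ is not identically zero on the current subspace, run $\textsf{Cut}(D,F^0)$ with the routine of Lemma 6. Halt at any acceptance. When the calibration restarts, begin the run again. By Lemma 5, some run completes after $O(n^2\log n)$ attempts.

Let $a$ be its output. By Lemma 6 and Theorem 4, $\langle a,x\rangle=0$ for every $x$ in the current subspace that has $x_1\ge0$ and satisfies all returned constraints. Intersect the subspace with $a^\perp$ and start a new calibration. The dimension drops, so there are at most $n$ such phases.

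When the process stops, every $x\in L$ with $x_1\ge0$ that satisfies all returned constraints lies in the final subspace. Hence it has $x_1=0$.

The bounds on calls and operations follow from Theorem 4. For the bit lengths, recompute each basis from the original one by Gaussian elimination. The minors, the scales $\beta$ and the query points then have polynomial length, and Lemma 5 covers the calibration. ∎

## Appendix D: Equilibrium Proofs

We first convert best responses into separation at real points.

**Lemma 11.** *Let $\mathcal X$ be an oracle polytope of size $n$, and let $x$ be a real point. With $\mathrm{poly}(n)$ operations and oracle calls, we can either find a valid inequality that $x$ violates, with $\mathrm{poly}(n)$-bit integer coefficients, or write $x$ as a convex combination of at most $n+1$ vertices.*

*Proof.* Let $\Pi$ be the polytope of pairs $(c,\delta)$ with $\|c\|_\infty\le1$, $|\delta|\le n2^n$, and $\langle c,v\rangle\le\delta$ for all vertices $v$ of $\mathcal X$. One oracle call separates over $\Pi$, and its vertices have $\mathrm{poly}(n)$ bits.

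Given any polynomial bit bound, the algorithm of Frank and Tardos (1987), applied to $(1,x)$, finds a rational point $\bar x$ with $\mathrm{poly}(n)$ bits. Every integer affine function within that bit bound has the same sign at $x$ and at $\bar x$. Choose the bound large enough to cover the vertices of $\Pi$ and the descriptions of all simplices spanned by vertices of $\mathcal X$.

Find a vertex of $\Pi$ maximizing $\langle c,\bar x\rangle-\delta$ (GLS, Chapter 6). If the value is positive, this vertex gives an inequality that $x$ violates. Otherwise $\bar x\in\mathcal X$, and GLS (Section 6.5) finds affinely independent vertices whose convex hull contains $\bar x$. The same simplex contains $x$, and a linear system gives the coefficients. ∎

The lemma also separates over the cone $\{(\tau,x):\tau\ge0,\ x\in\tau\mathcal X\}$. For $\tau\le0$, use the inequalities $\tau\ge0$ and $|x_i|\le2^n\tau$. In each application below, $\tau$ is the first coordinate in Theorem 7. Padding increases $n$ only polynomially, which preserves the standard bounds.

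### Proof of Theorem 8

Use variables $(\tau,x,y,c,d,\alpha)$, and let $L$ be defined by $c=A^\top y$ and $d=Ax$. The cut oracle enforces $x\in\tau\mathcal X$, $y\in\tau\mathcal Y$, and
$$\langle d,w\rangle\le\alpha\le\langle c,v\rangle\qquad\text{for all vertices }v\text{ of }\mathcal X\text{ and }w\text{ of }\mathcal Y .$$
Membership is handled by Lemma 11, and the displayed constraints by one best response for each player.

A point with $\tau=1$ satisfies all the constraints exactly when $(x,y)$ is an equilibrium of value $\alpha$. An equilibrium exists, so Theorem 7 must end in acceptance. Lemma 11 then gives the mixtures. ∎

### Proof of Theorem 9

Use variables $(\tau,x,s,y,g,\alpha)$, and let $L$ be defined by
$$s=\tau d-Qx,\qquad g=\tau c-Q^\top y,\qquad\alpha=\langle c,x\rangle-\langle d,y\rangle .$$
Enforce $x\in\tau\mathcal X$, $s\ge0$, $y\ge0$, and $\langle g,v\rangle\le\alpha$ for all vertices $v$.

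Take a solution with $\tau=1$. Its point $x$ is feasible for the program, and every feasible $x'$ satisfies
$$\langle c,x'\rangle\le\langle g,x'\rangle+\langle d,y\rangle\le\langle c,x\rangle .$$
So $x$ is optimal. Conversely, if the program is feasible, strong duality provides such a solution. Apply Theorem 7. ∎

### Proof of Theorem 10

Let $f(v)$ list the monomials that occur when the expressions $u_i(\psi(v_i),v_{-i})-u_i(v)$ are expanded in $v$ for a general affine map $\psi$. There are polynomially many. Each is affine in every player's strategy, and each takes integer values with $\mathrm{poly}(n)$ bits at vertex profiles.

There are real linear maps $G_i$ such that, for $\tau_i>0$,
$$\langle G_i(\tau_i,\psi_i),f(v)\rangle=\tau_i\big[u_i\big((\psi_i/\tau_i)(v_i),v_{-i}\big)-u_i(v)\big].$$

**Collecting profiles.** Use variables $(\tau,(\tau_i,\psi_i)_i,g)$, and let $L$ be defined by $g=\sum_iG_i(\tau_i,\psi_i)$. The cut oracle first enforces $\tau_i\ge0$ and $\psi_i\in\tau_i\Phi_i$.

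If these constraints hold, use Theorem 9 to find a fixed point $x_i\in\mathcal X_i$ of $\psi_i/\tau_i$ for each player. One exists by Brouwer's theorem. If $\tau_i=0$, let $x_i$ be any vertex. Then $\langle g,f(x)\rangle=0$.

This expression is affine in each $x_i$. So one oracle call per player replaces the $x_i$ by vertices, one at a time, without increasing it. We obtain a vertex profile $v$ with $\langle g,f(v)\rangle\le0$, and return the violated constraint $\langle g,f(v)\rangle\ge\tau$.

This oracle never accepts. Theorem 7 therefore ends with profiles $v^1,\dots,v^T$ such that no choice of the $(\tau_i,\psi_i)$ in their cones makes $\langle g,f(v^t)\rangle\ge1$ for all $t$. By homogeneity, no choice makes all these values positive. By the minimax theorem, some distribution on $v^1,\dots,v^T$ is a $\Phi$-equilibrium.

**Finding the distribution.** Let $\mathcal P=\operatorname{conv}\{f(v^t)\}$. Scanning the list gives an optimization oracle for $\mathcal P$. Under a distribution with mean $\bar f\in\mathcal P$, the expected gain of $\psi\in\Phi_i$ has the form $\langle c_i,\psi\rangle-\alpha_i$, where $(c_i,\alpha_i)$ is linear in $\bar f$.

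Apply Theorem 7 to the subspace defined by these linear relations. The constraints are $\bar f\in\tau\mathcal P$ and $\langle c_i,\psi\rangle\le\alpha_i$ for all vertices $\psi$ of each $\Phi_i$. This system is feasible, so a point is accepted. Lemma 11 writes $\bar f$ as a mixture of polynomially many of the $f(v^t)$, and this mixture is the required equilibrium.

The nested use of Theorem 9 and the scans of the list only multiply a constant number of bounds of the same form. The standard bounds are therefore preserved. ∎
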